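# A convergent Regge finite element method for the nonlinear Einstein equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We discretize the 3+1 vacuum Einstein equations in space by restricting a gauge-fixed ADM action to Regge finite elements of degree $r$. The curvature is Regge's distributional curvature, and the only stabilization is the squared residual of the Hamiltonian constraint. The scheme is symplectic and satisfies the discrete Hamiltonian constraint exactly. For $r\ge4$ we prove convergence of order $h^r$ to smooth solutions of the full nonlinear equations. The result holds on any closed 3-manifold, on unstructured quasi-uniform meshes, without symmetry or smallness assumptions.

## 1. Introduction

Regge [1] proposed in 1961 to discretize general relativity with simplicial metrics. A basic question is whether such a discretization can be made to converge to solutions of the initial value problem. Christiansen and Lin [2] write that "it seems that a good finite element formulation of the initial value problem of GR is not available". Their trace-enhanced elements are a step towards one: they make the indefinite kinetic form stably invertible on a flat background.

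The best previous results known to us are the following.

* **Curvature of a given metric.** Regge curvature converges when the discrete metrics approximate a known smooth metric. This is due to Cheeger, Müller and Schrader [3] in lowest order, and to Gawlik and Neunteufel [4] in higher order.
* **Regge calculus as an equation.** Continuous-time formulations go back to Piran and Williams [5] and Friedman and Jack [6]. There are convergence results for the linearization at flat space [7], including Christiansen's theorem on the eigenvalue problem [8]. Li [9] introduced the high-order elements and gave evidence that Regge calculus is unstable as an evolution scheme.
* **Other finite element methods.** Error estimates are known for the linearized Einstein–Bianchi system [10] and the linearized ADM system [11]. Dwivedi and Rupp [12] treat the Einstein–scalar system in spherical symmetry.
* **Nonlinear evolution of Regge metrics.** Gao, Gawlik and Li [13] prove convergence for two-dimensional Ricci flow.

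For difference and spectral methods applied to hyperbolic reductions, see [14]. We know of no earlier convergence theorem for a Regge-type or other finite element discretization of the nonlinear Einstein evolution without symmetry. Theorem 1 is such a theorem. It covers the standard Regge elements and, on flat tori, the trace-enhanced elements of [2, §4.1].

There are three obstacles. The kinetic and potential energies are both indefinite. Discretization destroys diffeomorphism invariance on a curved background. Finally, angle deficits place Regge metrics outside the natural energy space.

We impose the Hamiltonian constraint together with a mean curvature gauge condition, in the manner of Dirac and York [15]. We prove a Gårding inequality for the Hessian of the Regge action at an arbitrary smooth metric (Proposition 5), in a norm that requires no spatial gauge fixing. We then show that the discrete constraints determine their multipliers stably (Lemma 7). Nonlinear convergence follows by Strang's principle [16].

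**Scope.** Time is kept continuous. The momentum constraint is not imposed, but its residual converges to zero. We make no claim about unstabilized or lowest-order Regge calculus.

## 2. The method and the theorem

### 2.1. The equations

Let $M$ be a closed connected 3-manifold. For a spacetime metric $-N^2dt^2+g(t)$, the vacuum equations are

$$\dot g=2NK,\qquad \dot K=\nabla^2N-N(\operatorname{Ric}+\tau K-2K^2),\tag{2.1}$$

$$R=|K|^2-\tau^2,\qquad \operatorname{div}K=d\tau,\qquad \operatorname{tr}K=\tau. \tag{2.2}$$

Here $(K^2)_{ij}=K_{ik}K^k{}_j$. The mean curvature $\tau(t,x)$ is a prescribed gauge function. Taking the trace gives

$$-\Delta N+|K|^2N=-\dot\tau. \tag{2.3}$$

**Assumption.** $(g,K,N)$ is a smooth solution on $[0,t_*]\times M$ with $N>0$, and $K(t)\not\equiv0$ for each $t$.

Any compact vacuum slab foliated by closed connected spacelike slices, none totally geodesic, has this form in coordinates transported along the normals. In constant mean curvature time, where $\tau=\tau(t)$ and $\dot\tau\neq0$, the condition $K\not\equiv0$ follows from (2.3).

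### 2.2. Meshes and spaces

A mesh is a finite simplicial complex together with a homeomorphism onto $M$. We give each tetrahedron the affine coordinates of a regular tetrahedron of side $h$. On each closed tetrahedron the homeomorphism must be a smooth embedding. Its derivatives of each order, and the inverse of its differential, must be bounded independently of $h$.

Shape-regular quasi-uniform subdivisions of any smooth triangulation qualify. So do shape-regular quasi-uniform affine meshes of a flat torus. We write $T,F,E$ for tetrahedra, faces and edges, and $s$ for any of these. Polynomials and the derivatives $\partial$ refer to the affine coordinates.

Let $\mathcal V$ be the continuous piecewise smooth functions. Let $\mathcal S$ be the piecewise smooth symmetric covariant 2-tensors $\sigma$ whose pullback $\sigma|_s$ to each face and edge is single-valued. Piecewise smooth means smooth on each closed tetrahedron. The piecewise polynomials of degree at most $r$ in these spaces form the Lagrange space $V_h$ and the Regge space $\mathrm{Reg}_r$.

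We take $\Sigma_h=\mathrm{Reg}_r$. On an affine mesh of a flat torus, $\Sigma_h$ may instead be any subspace of $\mathrm{Reg}_r$ containing all continuous tensors of degree $r$. Put $Z_h=\Sigma_h^2$ and $Q_h=V_h^2$.

Sobolev norms $\|\cdot\|_k$, with $\|\cdot\|=\|\cdot\|_0$, refer to a fixed metric $\hat g$. For piecewise smooth fields set

$$|\sigma|_T=\sum_{j\le2}h^j\sup_T|\partial^j\sigma|,\qquad \|\sigma\|_h^2=\sum_Th^3|\sigma|_T^2 .$$

On finite element spaces, $\|\cdot\|_h$ is uniformly equivalent to $\|\cdot\|$. The energy space is

$$X=\{\rho+\mathcal L_u\hat g:\ \rho,u\in H^1\},\qquad \|\sigma\|_X=\inf(\|\rho\|_1+\|u\|_1),$$

where $u$ is a vector field. For $\sigma\in\mathcal S$ define

$$\|\sigma\|_{X_h}=\inf\{\|\sigma'\|_X+h^{-1}\|\sigma''\|_h:\ \sigma=\sigma'+\sigma'',\ \sigma'\in\mathcal S\cap X\}.$$

This splitting resembles that of Hiptmair and Xu [17]. For $y=(\sigma,\kappa)\in\mathcal S^2$ and $q=(\nu,\lambda)\in\mathcal V^2$ put

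$$\|y\|_Z=\|\sigma\|_{X_h}+\|\kappa\|,\qquad \|y\|_*=\|\sigma\|_h+h\|\kappa\|_h,\qquad \|q\|_Q=\|\nu\|_1+\|\lambda\| .$$

### 2.3. The scheme

In this subsection $z=(g,K)\in\mathcal S^2$ is arbitrary with $g$ positive definite, and $\mu$ is the volume element of $g$ on each simplex. Regge's scalar curvature is the measure

$$\mathcal R(g;v)=\sum_T\int_TvR\,\mu+2\sum_F\int_Fv[\![H]\!]\,\mu+2\sum_E\int_Ev\,\Theta_E\,\mu .$$

Here $[\![H]\!]$ is the sum of the two outward mean curvatures, and $\Theta_E$ is $2\pi$ minus the sum of the dihedral angles at $E$. The densities of the Hamiltonian constraint are

$$c_T=|K|^2-\tau^2-R,\qquad c_F=-2[\![H]\!],\qquad c_E=-2\Theta_E .$$

For $m=(N,\lambda)$ and a parameter $\alpha>0$, define

$$\Phi(z;m)=\sum_s\int_sNc_s\,\mu+\int_M\lambda(\operatorname{tr}K-\tau)\,\mu,$$

$$\mathcal H(z,m)=\Phi(z;m)-2\int_M\dot\tau\,\mu+\frac\alpha2\sum_sh^{\dim s-1}\int_sc_s^2\,\mu .$$

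Both depend on $t$ through $\tau$. The scheme requires stationarity of the action

$$\int_0^{t_*}\Big(\int_M\langle K,\dot g\rangle\,\mu-\mathcal H(z,m)\Big)\,dt \tag{2.4}$$

among curves $z_h=(g_h,K_h)\in Z_h$ and $m_h=(N_h,\lambda_h)\in Q_h$.

To write out the equations, let $(\cdot,\cdot)$ be the $L^2$ product of $g$. Set $\Omega\sigma=\frac12(\langle K,\sigma\rangle g-(\operatorname{tr}\sigma)K)$ and

$$\omega_z\big((\sigma,\kappa),(\sigma',\kappa')\big)=(\sigma,\kappa')-(\kappa,\sigma')+(\Omega\sigma,\sigma').$$

This is minus the exterior derivative of the one-form $(K,dg)$. With $D$ denoting the derivative in $z$, the scheme reads

$$\omega_{z_h}(\dot z_h,w)=D\mathcal H(z_h,m_h)[w]\qquad\forall w\in Z_h, \tag{2.5}$$

$$\Phi(z_h;p)=0\qquad\forall p\in Q_h. \tag{2.6}$$

It uses no background metric. Equation (2.6) consists of the discrete Hamiltonian constraint and the discrete gauge condition.

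From now on, $z=(g,K)$ and $m=(N,0)$ denote the exact solution.

**Theorem 1.** *Let $r\ge4$. There is $\alpha_0$, depending only on the solution, on $r$ and on the mesh constants, with the following property. For each $\alpha\ge\alpha_0$ there are $h_0,C>0$ such that, for $h\le h_0$:*

1. *There are discrete data $z_h(0)\in Z_h$, constructed from $z(0)$, that satisfy (2.6) and $\|z_h(0)-z(0)\|_Z\le Ch^r$.*
2. *With these data, (2.5)–(2.6) has a unique solution on all of $[0,t_*]$. The metric $g_h$ is positive definite, $N_h>0$, and*
$$\sup_{[0,t_*]}\Big(\|g_h-g\|_{X_h}+\|K_h-K\|+\|N_h-N\|_1+\|\lambda_h\|\Big)\le Ch^r .$$
3. *We have $\|g_h-g\|\le Ch^r$. The elementwise Riemann tensor of $g_h$ converges uniformly, with error $O(h^{r-7/2})$. The elementwise residual of the momentum constraint is $O(h^{r-1})$ in $L^2$.*
4. *Near this solution, (2.6) defines symplectic submanifolds of $(Z_h,\omega)$, and the discrete flow between them is symplectic.*

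### 2.4. Conventions

Constants in $\lesssim$ and $O(\cdot)$ are independent of $h$ and $t$. They are also independent of $\alpha$ until $\alpha$ is fixed in Section 5. A coefficient is *uniformly smooth* if each of its space and time derivatives is bounded independently of $h$. A dot on a bilinear form differentiates its coefficients in time. Note that $\|\sigma\|\lesssim\|\sigma\|_{X_h}\le h^{-1}\|\sigma\|_h$.

Let $I_h$ be the canonical Regge interpolant [9]. For scalars, and for the subspaces allowed on the torus, let it be the Lagrange interpolant. It is local, bounded in the maximum norm, and reproduces polynomials of degree $r$. Hence, for continuous piecewise smooth fields,

$$|\sigma-I_h\sigma|_T\lesssim h^{r+1}\sup_T|\partial^{r+1}\sigma|. \tag{2.7}$$

Let $P$ be the $L^2(g(t))$-projection onto $\Sigma_h$. For a fixed smooth tensor $S$ and $v\in V_h$ we have the superapproximation bounds (cf. [18])

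$$\|vS-P(vS)\|_h\lesssim h^2\|v\|_1\lesssim h\|v\|,\qquad \|P(vS)\|_{X_h}\lesssim\|v\|_1. \tag{2.8}$$

Indeed $\partial^{r+1}v=0$, so (2.7) and inverse estimates give the first bound with $I_h$ in place of $P$. It passes to $P$ because $\|P(vS)-I_h(vS)\|_h\lesssim\|vS-I_h(vS)\|$. For the last bound take $\sigma'=vS$.

## 3. The linearized Regge curvature

We use the first variation formula of Gawlik and Neunteufel [4, §3]. For any positive definite $g\in\mathcal S$, and for $\rho\in\mathcal S$ and $v\in\mathcal V$,

$$\begin{aligned}D_g\mathcal R(g;v)[\rho]={}&\sum_T\int_T\langle\nabla^2v-g\Delta v-vG,\rho\rangle\,\mu\\&+\sum_F\int_F\big\langle[\![\partial_nv]\!]\,g|_F-v[\![\mathrm{II}-Hg|_F]\!],\ \rho|_F\big\rangle\,\mu+\sum_E\int_Ev\,\Theta_E\operatorname{tr}(\rho|_E)\,\mu .\end{aligned}\tag{3.1}$$

Here $G=\operatorname{Ric}-\frac12Rg$ and $\mathrm{II}$ is the second fundamental form. The formula is a sum of identities on single tetrahedra, so it holds on triangulated closed manifolds. For smooth $g$ and $v$ it reduces to $\int W(g,v)\cdot\rho$, where

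$$W(g,v)=(\nabla^2v-g\Delta v-vG)^\sharp\mu .$$

At the exact solution define

$$a(\sigma,\rho)=-D_g^2\mathcal R(g;N)[\sigma,\rho],\qquad b(\sigma,v)=D_g\mathcal R(g;v)[\sigma],\qquad \theta_E(\sigma)=D_g\Theta_E[\sigma].$$

The form $a$ is symmetric. Let $\mathsf A\sigma=-D_gW(g,N)[\sigma]$ and $\mathsf B\sigma=D_g(R\mu)[\sigma]$ be the usual linearized differential operators, which have smooth coefficients.

If $\sigma\in\mathcal S$ and $\rho,v$ are smooth, then in the sense of distributions

$$a(\sigma,\rho)=\int\sigma\cdot\mathsf A\rho=\langle\mathsf A\sigma,\rho\rangle,\qquad b(\sigma,v)=\langle\mathsf B\sigma,v\rangle. \tag{3.2}$$

To see the first identity, apply (3.1) in the direction $\sigma$ at the smooth metrics $g+\epsilon\rho$, and differentiate in $\epsilon$.

Differentiating (3.1), and the definition of $\mathcal R$, gives for all $\sigma,\rho\in\mathcal S$ and $v\in\mathcal V$

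$$a(\sigma,\rho)=\sum_s\int_s\mathsf A_s\sigma\cdot\rho|_s,\qquad b(\sigma,v)=\sum_s\int_s(\mathsf B_s\sigma)\,v. \tag{3.3}$$

These integrals use the Euclidean measure of the affine coordinates. Each density is a linear combination, with uniformly smooth coefficients, of derivatives of $\sigma$ of order at most $\dim s-1$ on the tetrahedra containing $s$. Since $\Theta_E(g)=0$, the density $\mathsf A_E\sigma$ is a multiple of $\theta_E(\sigma)$, and $|\mathsf B_E\sigma|\simeq|\theta_E(\sigma)|$.

Let $d$ be any of $a,\dot a,b,\dot b$, with densities $\mathsf D_s$. Put

$$[\mathsf D\sigma]^2=\sum_sh^{\dim s-1}\|\mathsf D_s\sigma\|_{L^2(s)}^2 .$$

Scaling and the Cauchy–Schwarz inequality give

$$[\mathsf D\sigma]\lesssim h^{-1}\|\sigma\|_h,\qquad |d(\sigma,\psi)|\lesssim[\mathsf D\sigma]\,h^{-1}\|\psi\|_h. \tag{3.4}$$

Let $\|v\|_{2,h}^2=\sum_T\|v\|^2_{H^2(T)}+h^{-1}\sum_F\|[\![dv]\!]\|_{L^2(F)}^2$, where $[\![dv]\!]$ is the jump of the differential. Formula (3.1) at the smooth metric $g$ gives

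$$|b(\sigma,v)|+|\dot b(\sigma,v)|\lesssim\|\sigma\|_h\|v\|_{2,h},\qquad\text{and}\quad\|v\|_{2,h}\lesssim h^{-1}\|v\|_1\ \text{ for }v\in V_h. \tag{3.5}$$

**Lemma 2.**

(a) *The forms $a,\dot a$ extend from smooth fields to bounded forms on $X\times X$, and $b,\dot b$ extend to bounded forms on $X\times H^1$. For arguments in $\mathcal S\cap X$ and $\mathcal V$, the extensions agree with the forms defined above.*

(b) *If $\sigma\in\mathcal S$ and $\theta_E(\sigma)=0$ for all $E$, then $\sigma\in X$ and*
$$c\|\sigma\|_X^2\le a(\sigma,\sigma)+C\big(\|\mathsf B\sigma\|_{-1}^2+\|\sigma\|^2\big).$$

*Proof.* (a) In a chart, $(\mathcal L_ug)_{ij}=\partial_iu_j+\partial_ju_i-2\Gamma_{ij}^ku_k$. Replacing $\hat g$ by $g(t)$ therefore gives the same space $X$, with a uniformly equivalent norm. The same formula shows that multiplication by smooth functions is bounded on $X$. It also shows that mollification in charts, after a partition of unity, converges in $X$.

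All four forms are bounded on $H^1\times H^1$, so it suffices to treat arguments $\mathcal L_ug$. Diffeomorphism covariance of $R\mu$ and of $W$ gives, for smooth fields,

$$b(\mathcal L_ug,v)=\int v\,\mathcal L_u(R\mu),\qquad a(\mathcal L_ug,\rho)=b(\rho,u(N))-\int\mathcal L_uW(g,N)\cdot\rho. \tag{3.6}$$

The first identity bounds $b$ on $X\times H^1$. The second then gives $|a(\mathcal L_ug,\rho)|\lesssim\|u\|_1\|\rho\|_X$, which bounds $a$ by symmetry.

Next differentiate (3.6) in time, keeping the one-form $u^\flat$ fixed. Then $\partial_t(\mathcal L_ug)=-2\dot\Gamma^ku_k$ and $\partial_tu$ are both $O(\|u\|_1)$ in $H^1$. The differentiated identities therefore bound first $\dot b$ and then $\dot a$.

For the agreement, let $\sigma,\rho\in\mathcal S\cap X$, and let $\rho_\epsilon$ be the mollifications of $\rho$. By (3.2) the two definitions agree on $(\sigma,\rho_\epsilon)$. We have $\rho_\epsilon\to\rho$ in $X$. Also $\rho_\epsilon|_s\to\rho|_s$ boundedly at interior points of $s$, because all adjacent tetrahedra give the same pullback. So we may pass to the limit in (3.3). The same argument applies to $\dot a$, $b$ and $\dot b$.

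(b) By (3.2) and (3.3), $\mathsf A\sigma$ consists of bounded densities on tetrahedra and faces. Hence $\mathsf A\sigma\in H^{-1}$.

We use a variant of the Berger–Ebin decomposition [19]. By Korn's inequality there is $u\in H^1$ with

$$(\mathcal L_ug,\mathcal L_{u'}g)+(u,u')=(\sigma,\mathcal L_{u'}g)\qquad\forall u'\in H^1 .$$

Then $\rho=\sigma-\mathcal L_ug$ satisfies $-2\operatorname{div}\rho=u^\flat$, and $\|u\|_1+\|\rho\|\lesssim\|\sigma\|$.

Identify densities with tensors using $g$. The standard formula for the linearized Ricci tensor gives, up to terms that are $O(\|\sigma\|)$ in $H^{-1}$,

$$\mathsf A\rho=\tfrac N2\big(-\Delta\rho-\nabla^2\operatorname{tr}\rho+g\,\Delta\operatorname{tr}\rho\big),\qquad \mathsf B\sigma=-\Delta\operatorname{tr}\rho .$$

By (a), $\mathsf A\rho\in H^{-1}$. The trace of the first equation shows that $\operatorname{tr}\rho\in H^1$, and the equation itself then shows that $\rho\in H^1$. Thus $\sigma\in X$.

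Put $\Lambda=\|\mathsf B\sigma\|_{-1}+\|\sigma\|$. The second equation gives $\|\operatorname{tr}\rho\|_1\lesssim\Lambda$. Testing the first with $\rho$ gives $a(\rho,\rho)\ge c\|\rho\|_1^2-C\Lambda^2$. Finally, (a) gives $|a(\sigma,\sigma)-a(\rho,\rho)|\lesssim\Lambda(\|\rho\|_1+\Lambda)$. Young's inequality completes the proof. ∎

Let $\beta_i$ be the piecewise linear hat function of the vertex $i$.

**Lemma 3.** *For $\sigma,\rho\in\mathrm{Reg}_r$ and each of the four families of densities,*

$$[\mathsf D\sigma]\lesssim\|\sigma\|_{X_h},\qquad |a(\sigma,\rho)|+|\dot a(\sigma,\rho)|\lesssim\|\sigma\|_{X_h}\|\rho\|_{X_h}.$$

*For $\sigma\in\mathcal S$ and $v\in V_h$, we have $|b(\sigma,v)|+|\dot b(\sigma,v)|\lesssim\|\sigma\|_{X_h}\|v\|_1$.*

*Proof.* Split $\sigma=\sigma'+\sigma''$ as in the definition of the norm. The last assertion follows from Lemma 2(a) and (3.5). Likewise, Lemma 2(a) and (3.4) give, for continuous piecewise smooth $\psi$,

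$$|d(\sigma,\psi)|\lesssim\|\sigma\|_{X_h}\,h^{-1}\|\psi\|_h. \tag{3.7}$$

We now use Verfürth's bubble argument [20]. Near each $s$, express test tensors in a chart from a fixed finite atlas of $M$, and regard $\mathsf D_s\sigma$ as acting on their components. Freezing the coefficients of $\mathsf D_s$ at a point gives a polynomial $p_s$ of degree at most $r$ on $s$. The coefficients vary by $O(h)$, so

$$\sum_sh^{\dim s-1}\|\mathsf D_s\sigma-p_s\|^2_{L^2(s)}\lesssim\|\sigma\|^2 .$$

Extend $p_s$ as a homogeneous polynomial of degree $r$ in the $\beta_i$ with $i\in s$. Put

$$\eta_j^2=\sum_{\dim s=j}h^{j-1}\|p_s\|^2_{L^2(s)},\qquad \psi_j=\sum_{\dim s=j}h^{j-1}p_s\prod_{i\in s}\beta_i .$$

The summand belonging to $s$ is continuous and vanishes on every other simplex of dimension at most $j$. Also $h^{-1}\|\psi_j\|_h\lesssim\eta_j$. Inserting $\psi_j$ in (3.7) gives

$$\eta_j^2\lesssim\Big(\|\sigma\|_{X_h}+\sum_{k>j}\eta_k\Big)\eta_j .$$

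Taking $j=3,2,1$ in turn proves the first bound.

For the second, write

$$a(\sigma,\rho)=a(\sigma',\rho')+a(\sigma,\rho'')+a(\rho,\sigma'')-a(\sigma'',\rho'').$$

Apply Lemma 2(a), (3.4) and the first bound. The same works for $\dot a$. ∎

## 4. A Gårding inequality for the Regge action

We first show that the angle deficits can be removed at a cost controlled by the deficits themselves.

**Lemma 4.** *For $\sigma\in\mathrm{Reg}_r$ there is $\sigma''\in\mathcal S$ with $\theta_E(\sigma'')=\theta_E(\sigma)$ for all $E$, and*

$$h^{-2}\|\sigma''\|_h^2\lesssim\sum_E\|\theta_E(\sigma)\|_{L^2(E)}^2+\|\sigma\|^2. \tag{4.1}$$

*Proof.* For functions on an edge put $|f|_E=\sum_{j\le3}h^j\sup_E|f^{(j)}|$. Freezing coefficients and using norm equivalence for polynomials gives

$$|\theta_E(\sigma)|_E\lesssim\vartheta_E:=h^{-1/2}\|\theta_E(\sigma)\|_{L^2(E)}+h\sum_{T\supset E}|\sigma|_T .$$

The sum $h\sum_E\vartheta_E^2$ is bounded by a constant times the right side of (4.1). It therefore suffices to construct $\sigma''$ with $|\sigma''|_T\lesssim\sum_{E\cap T\ne\emptyset}\vartheta_E$.

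*Vertices.* Fix a vertex $i$ with $n$ incident edges. The tangent cones of its tetrahedra form a complete simplicial fan in the Euclidean space $(T_iM,g)$. Consider the piecewise constant tensors $\rho$ on the star of $i$ with single-valued pullbacks. They can be identified with such tensors on the fan. Consider the linear map

$$\rho\mapsto\big(\theta_E(\rho)(i)\big)_{E\ni i}. \tag{4.2}$$

On the fan, with its flat metric and $N=1$, only the edge terms of (3.3) survive for such $\rho$. So $\rho$ is in the kernel of (4.2) exactly when its distributional linearized curvature vanishes. By Saint-Venant's theorem, this means that $\rho$ is the symmetric gradient of a vector field in $H^1_{\rm loc}$. That field is affine on each cone, and hence continuous.

The kernel therefore has dimension $3(n+1)-6$. Consequently the rank of (4.2) depends only on the combinatorial type of the star.

Finitely many types occur. The fans of one type are images of a fixed cone complex under uniformly bi-Lipschitz piecewise linear homeomorphisms, and such maps form a compact family. The pseudoinverse is continuous on matrices of constant rank. Hence (4.2) has a uniformly bounded right inverse on its range.

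The vector $(\theta_E(\sigma)(i))_{E\ni i}$ lies in this range, since it is the image of the values of $\sigma$ at $i$. Choose a preimage $\rho_i$ of size $\lesssim\max_{E\ni i}\vartheta_E$, and put $\sigma_1=\sum_i\beta_i\rho_i\in\mathrm{Reg}_1$. Then $\theta_E(\sigma-\sigma_1)$ vanishes at both ends of every edge.

*Edges.* For each edge $E=[0,1]$ choose one tetrahedron $T=[0,1,2,3]$. Let

$$\rho_E=h^2\beta_0\beta_1\,d\beta_2\odot d\beta_3$$

on $T$, and let $\rho_E=0$ elsewhere. This is one of Li's bubbles [9]. Its pullback to every face vanishes, so $\rho_E\in\mathcal S$. The full tensor vanishes on all edges other than $E$.

In the plane $g$-orthogonal to $E$, let $v_2,v_3$ be the basis dual to $d\beta_2,d\beta_3$. These vectors have length $\simeq h$ and enclose the dihedral angle. The perturbation $d\beta_2\odot d\beta_3$ preserves this plane and both lengths, and changes $g(v_2,v_3)$ at a fixed nonzero rate. Hence $\theta_E(\rho_E)=\beta_0\beta_1w_E$, with $w_E$ and $1/w_E$ uniformly smooth.

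The function

$$f_E=\frac{\theta_E(\sigma-\sigma_1)}{\beta_0\beta_1w_E}$$

is smooth on $E$, and its scaled $C^2$ norm is $\lesssim|\theta_E(\sigma-\sigma_1)|_E$. Extend it to $T$ as a function of $\beta_1$. Then $\sigma''=\sigma_1+\sum_Ef_E\rho_E$ has the required properties. ∎

Define $|\sigma|_b=\sup_{0\ne v\in V_h}b(\sigma,v)/\|v\|_1$.

**Proposition 5.** *There are $c,C_0>0$ such that, for all $\sigma\in\mathrm{Reg}_r$,*

$$c\|\sigma\|_{X_h}^2\le a(\sigma,\sigma)+C_0\big([\mathsf B\sigma]^2+|\sigma|_b^2+\|\sigma\|^2\big).$$

*Proof.* Let $\Lambda=[\mathsf B\sigma]+|\sigma|_b+\|\sigma\|$. Take $\sigma''$ from Lemma 4 and set $\sigma'=\sigma-\sigma''$. Then $h^{-1}\|\sigma''\|_h\lesssim\Lambda$. By (3.4) and (3.5),

$$[\mathsf B\sigma']+|\sigma'|_b+\|\sigma'\|\lesssim\Lambda .$$

For smooth $v$, its Clément interpolant $v_h\in V_h$ satisfies

$$\|v_h\|_1^2+h^{-2}\|v-v_h\|^2+h^{-1}\sum_F\|v-v_h\|_{L^2(F)}^2\lesssim\|v\|_1^2 .$$

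Since $\mathsf B\sigma'$ has no edge terms,

$$|b(\sigma',v)|\le|b(\sigma',v_h)|+|b(\sigma',v-v_h)|\lesssim\Lambda\|v\|_1 .$$

Thus $\|\mathsf B\sigma'\|_{-1}\lesssim\Lambda$. We also have $\|\sigma\|_{X_h}\le\|\sigma'\|_X+C\Lambda$. Lemma 2(b) therefore gives $a(\sigma',\sigma')\ge c\|\sigma\|_{X_h}^2-C\Lambda^2$.

Finally, by (3.4) and Lemma 3,

$$|a(\sigma,\sigma)-a(\sigma',\sigma')|=|2a(\sigma,\sigma'')-a(\sigma'',\sigma'')|\lesssim\Lambda\|\sigma\|_{X_h}+\Lambda^2 .$$

Young's inequality finishes the proof. ∎

## 5. The linearized scheme

Write $\omega=\omega_z$, $A=D^2\mathcal H(z,m)$ and $B(y,q)=D\Phi(z;q)[y]$. For $y=(\sigma,\kappa)$ and $q=(\nu,\lambda)$,

$$B(y,q)=(\kappa,2\nu K+\lambda g)+(\sigma,\nu U-\lambda K)-b(\sigma,\nu), \tag{5.1}$$

where $U=-2K^2+\frac12(|K|^2-\tau^2)g$. Define

$$Y_1=2\Omega K-U=\tfrac12(|K|^2+\tau^2)g-\tau K+2K^2,\qquad Y_2=\Omega g+K=\tfrac12(\tau g-K).$$

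From $R=|K|^2-\tau^2$ we obtain

$$\operatorname{tr}Y_1+\tfrac12R=4|K|^2,\qquad \operatorname{tr}Y_2=\tau,\qquad 2\langle Y_2,K\rangle+\operatorname{tr}U-\tfrac12R=-2|K|^2. \tag{5.2}$$

Taking the trace of $W$ and using Lemma 2(a), we get for $v,\nu\in\mathcal V$

$$b(vg,\nu)=2(\nabla v,\nabla\nu)+\tfrac12(Rv,\nu). \tag{5.3}$$

Since $K\not\equiv0$, the form

$$L(\nu,v)=(\nabla\nu,\nabla v)+(|K|^2\nu,v)$$

is coercive on $H^1$. By compactness of $[0,t_*]$, the coercivity is uniform in $t$.

### 5.1. Consistency

The exact solution satisfies (2.5)–(2.6) for all $w\in\mathcal S^2$ and $p\in\mathcal V^2$. Indeed all $c_s$ vanish and $\operatorname{tr}K=\tau$. So (2.6) holds, and the stabilization has zero first derivative. By (3.1), equation (2.5) becomes

$$\dot g=2NK,\qquad \dot K=NY_1+\nabla^2N-g\Delta N-NG+\dot\tau g .$$

The right side of the second equation equals

$$\nabla^2N-N(\operatorname{Ric}+\tau K-2K^2)+(-\Delta N+|K|^2N+\dot\tau)\,g .$$

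So both equations hold by (2.1) and (2.3).

### 5.2. Coercivity and continuity

Since the $c_s$ vanish at the exact solution,

$$A(y,y)=a(\sigma,\sigma)+2(N\kappa,\kappa)+\alpha\sum_sh^{\dim s-1}\int_s(Dc_s[y])^2\mu+A_0(y,y).$$

Here $A_0$ has smooth coefficients, contains no derivatives, and has no term quadratic in $\kappa$. The density of $Dc_s[y]\,\mu$ is $-\mathsf B_s\sigma$, plus terms without derivatives when $s$ is a tetrahedron. The sum multiplying $\alpha$ is therefore at least $c[\mathsf B\sigma]^2-Ch^2\|y\|^2$.

By Proposition 5 there is $\alpha_0$ such that, for $\alpha\ge\alpha_0$ and $h$ small depending on $\alpha$,

$$c\|y\|_Z^2\le A(y,y)+C\big(\|\sigma\|^2+|\sigma|_b^2\big)\qquad\forall y\in Z_h. \tag{5.4}$$

Fix such an $\alpha$. Lemma 3 and (3.4) give the following bounds for $w\in Z_h$:

$$\begin{aligned}
|A(y,w)|+|\dot A(y,w)|&\lesssim\|y\|_Z\|w\|_Z&&(y\in Z_h),\\
|A(y,w)|+|\dot A(y,w)|&\lesssim h^{-1}\|y\|_h\|w\|_Z&&(y\in\mathcal S^2),\\
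|B(y,p)|+|\dot B(y,p)|&\lesssim\|y\|_Z\|p\|_Q&&(y\in\mathcal S^2,\ p\in Q_h),\\
|B(w,p)|+|\dot B(w,p)|&\lesssim h^{-1}\|p\|_h\|w\|_Z&&(p\in\mathcal V^2).
\end{aligned}\tag{5.5}$$

### 5.3. Constraints and multipliers

**Lemma 6.** *For small $h$, the map $y\mapsto B(y,\cdot)$ from $(Z_h,\|\cdot\|_Z)$ to the dual of $(Q_h,\|\cdot\|_Q)$ has a uniformly bounded linear right inverse.*

*Proof.* For $(\phi,\psi)\in Q_h$ put $y=(\phi g,\ \psi g+\phi Y_2)$. By (5.1)–(5.3),

$$B(y,(\nu,\lambda))=3(\psi,\lambda)+2(\tau\psi,\nu)-2L(\phi,\nu).$$

This is a triangular isomorphism $Q_h\to Q_h'$ with uniformly bounded inverse. By (2.8), applying $P$ to both components changes $y$ by $O(h\|(\phi,\psi)\|_Q)$ in the $Z$-norm. By (5.5), the perturbed map is still uniformly invertible for small $h$. ∎

**Lemma 7.** *Let $h$ be small. Suppose that $x=(\xi,\zeta)\in Z_h$ and $q=(\nu,\lambda)\in Q_h$ satisfy*

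$$|\omega(x,w)-B(w,q)|\le\delta_0\|w\|_Z\quad\forall w\in Z_h,\qquad |B(x,p)|\le\delta_0\|p\|_Q\quad\forall p\in Q_h .$$

*Then $\|x\|_*+\|q\|_Q+|\xi|_b\lesssim\delta_0$.*

*Proof.* Put $\delta=\delta_0+h\|q\|_Q$. Testing with $w=(0,\kappa')$ and using (2.8) gives

$$\xi=2\nu K+\lambda g+f,\qquad f\in\mathcal S,\quad\|f\|_h\lesssim\delta. \tag{5.6}$$

Testing with $w=(\rho,0)$ gives

$$(\zeta,\rho)=(\Omega\xi-\nu U+\lambda K,\rho)+b(\rho,\nu)+O(\delta_0\|\rho\|_{X_h}). \tag{5.7}$$

Take $\rho=\zeta$ and use $\|\zeta\|_{X_h}\lesssim h^{-1}\|\zeta\|$. Together with (5.6), this yields

$$\|x\|_*\lesssim\delta_0+\|q\|_Q. \tag{5.8}$$

Next take $\rho=P(vS)$ in (5.7), with $v\in V_h$ and $S=g$ or $S=K$. The left side equals $(\zeta,vS)$ exactly. On the right, use (2.8), (5.6) and Lemma 3 to get

$$(\zeta,vS)=(\nu Y_1+\lambda Y_2,vS)+b(vS,\nu)+O(\delta\|v\|_1). \tag{5.9}$$

*Estimate of $\nu$.* By (5.6), (5.9), (5.2) and (5.3),

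$$B(x,(0,v))=(\zeta,vg)-(\xi,vK)=2L(\nu,v)+O(\delta\|v\|_1).$$

The terms in $\lambda$ cancel because $\operatorname{tr}Y_2=\tau$. Taking $v=\nu$ gives $\|\nu\|_1\lesssim\delta$.

*Estimate of $\lambda$.* We have

$$B(x,(v,0))=2(\zeta,vK)+(\xi,vU)-b(\xi,v). \tag{5.10}$$

Insert (5.6) and (5.9). Every term containing $\nu$ is $O(\delta\|v\|_1)$. By (5.2) and (5.3), the terms containing $\lambda$ sum to $-2L(\lambda,v)$. Hence, by (3.5),

$$2|L(\lambda,v)|\le|b(f,v)|+C\delta\|v\|_1\lesssim\delta\|v\|_{2,h}. \tag{5.11}$$

Solve $-\Delta\phi+|K|^2\phi=\lambda$, so that $\|\phi\|_2\lesssim\|\lambda\|$. Let $v\in V_h$ be the $L$-orthogonal projection of $\phi$. Then $\|\phi-v\|_1\lesssim h\|\phi\|_2$.

This implies $\|v\|_{2,h}\lesssim\|\phi\|_2$. For the element terms, apply an inverse estimate to $v$ minus a local linear approximation of $\phi$. For the jumps, apply the scaled trace inequality to $d(v-\phi)$.

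Now (5.11) gives $(\lambda,\lambda)=L(\lambda,\phi)=L(\lambda,v)\lesssim\delta\|\lambda\|$.

We have shown $\|q\|_Q\lesssim\delta_0+h\|q\|_Q$. For small $h$ it follows that $\|q\|_Q\lesssim\delta_0$. Then (5.8) bounds $\|x\|_*$, and (5.9)–(5.10) bound $|\xi|_b$. ∎

## 6. Proof of Theorem 1

Let $\ell(y,w)=D\omega_z[y](\dot z,w)$. The coefficient of $\kappa'$ in $\omega_z$ does not depend on $K$. Therefore

$$\ell\big((\sigma,\kappa),(\sigma',\kappa')\big)=\ell_1\big((\sigma,\kappa),\sigma'\big)+\ell_2(\sigma,\kappa'),$$

where $\ell_1$, $\ell_2$ and their time derivatives are bounded on $L^2$.

**Lemma 8.** *Let $e,x,w\in\mathcal S^2$ and $n,p\in\mathcal V^2$. Suppose $\varrho:=h^{-7/2}\|e\|_*\le1$ and $h$ is small. Put $\Gamma=\|e\|_*+\|x\|_*+\|n\|_h$. Then*

$$\begin{aligned}\omega_{z+e}(\dot z+x,w)&-D\mathcal H(z+e,m+n)[w]\\&=\omega(x,w)-B(w,n)+\ell(e,w)-A(e,w)+O(\varrho\Gamma\|w\|_*),\end{aligned}\tag{6.1}$$

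$$D\Phi(z+e;p)[\dot z+x]+\partial_t\Phi(z+e;p)=B(x,p)+\dot B(e,p)+O(\varrho\Gamma\|p\|_h), \tag{6.2}$$

$$\Phi(z+e;p)=B(e,p)+O(\varrho\|e\|_*\|p\|_h). \tag{6.3}$$

*Proof.* Use the scaled variables $(g,h\partial g,h^2\partial^2g,hK)$ on each tetrahedron. The scaled variables of $e$ are $O(h^{-3/2}\|e\|_*)=O(h^2)$. So along the segment from $z$ to $z+e$ they stay in a fixed compact set on which the metric is positive definite.

The functions $h^2R$, $h[\![H]\!]$ and $\Theta_E$ are uniformly smooth in these variables. Consequently, the integrand on $s$ of each of $\Phi$, $\partial_t\Phi$, $\mathcal H$ and $\omega$ is $h^{1-\dim s}$ times a uniformly smooth function of the scaled variables and the remaining arguments. It is affine in the multipliers, and $\omega$ is bilinear in its two scaled arguments.

Expand in $e$. The constant terms vanish by Section 5.1, and the linear terms are those displayed. Each remainder is an average of trilinear expressions in one of the triples

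$$(e,e,w),\quad(e,x,w),\quad(e,n,w),\quad(e,e,p),\quad(e,x,p).$$

The smooth fields $\dot z$ and $m$ enter as bounded coefficients.

Each simplex contributes at most $Ch$ times the product of three local scaled maximum norms. Estimate one factor in $\ell^\infty$ over the mesh and the other two in $\ell^2$. This gives the factor $h\cdot h^{-3/2}\cdot h^{-3}=h^{-7/2}$ times the product of the three global norms. ∎

Let $\eta=I_hz-z$ and $\eta_m=I_hm-m$. By (2.7), these fields and their time derivatives are $O(h^{r+1})$ in $\|\cdot\|_h$. Write

$$y=(\sigma,\kappa)=z_h-I_hz,\qquad q=m_h-I_hm,\qquad \varepsilon=\|y\|_Z+h^r .$$

Recall that $\|w\|_*\lesssim\|w\|_Z$ on $Z_h$ and $\|p\|_h\lesssim\|p\|_Q$ on $Q_h$.

We work in the tube $\|y\|_Z<h^{15/4}$. Since $r\ge4$, the error $e=y+\eta$ satisfies $\|e\|_*\lesssim\varepsilon$ and $\varrho\lesssim h^{1/4}$ there.

**Step 1: initial data.** At $t=0$, (6.3) and (5.5) give

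$$\Phi(I_hz+y;\cdot)=B(y,\cdot)+\Psi(y),\qquad\|\Psi(y)\|_{Q_h'}\lesssim h^r+h^{1/4}\|y\|_Z .$$

Let $B^+$ be the right inverse from Lemma 6. For $C_1$ large and $h$ small, the continuous map $y\mapsto-B^+\Psi(y)$ sends the ball $\|y\|_Z\le C_1h^r$ to itself. Brouwer's theorem gives a fixed point, which proves assertion 1.

**Step 2: reduction to an ODE.** For these data, (2.6) is equivalent to

$$D\Phi(z_h;p)[\dot z_h]+\partial_t\Phi(z_h;p)=0\qquad\forall p\in Q_h. \tag{6.4}$$

For given $(t,z_h)$ in the tube, (2.5) and (6.4) form a square linear system for $(\dot z_h,m_h)$.

The remainders in (6.1) and (6.2) are affine in $(x,n)$. Their linear parts therefore obey the same bounds with $\Gamma$ replaced by $\|x\|_*+\|n\|_h$. So a solution $(x,n)\in Z_h\times Q_h$ of the homogeneous system satisfies the hypotheses of Lemma 7 with

$$\delta_0\lesssim h^{1/4}(\|x\|_*+\|n\|_Q).$$

For small $h$ it must vanish, and the system is invertible.

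Thus the scheme is a smooth ODE for $z_h$ in the tube, and $m_h$ is a smooth function of $(t,z_h)$. A unique solution exists for as long as it stays in the tube.

**Step 3: velocities and multipliers.** Define

$$\mathcal D(w)=A(\eta,w)-\ell(\eta,w)+B(w,\eta_m)-\omega(\dot\eta,w).$$

By (5.5), $|\mathcal D(w)|+|\dot{\mathcal D}(w)|\lesssim h^r\|w\|_Z$ on $Z_h$.

Put $\Gamma'=\varepsilon+\|\dot y\|_*+\|q\|_Q$. Lemma 8 turns (2.5) and (6.4) into

$$\omega(\dot y,w)-B(w,q)=A(y,w)-\ell(y,w)+\mathcal D(w)+O(h^{1/4}\Gamma'\|w\|_*), \tag{6.5}$$

$$B(\dot y,p)=-\dot B(y+\eta,p)-B(\dot\eta,p)+O(h^{1/4}\Gamma'\|p\|_h). \tag{6.6}$$

By (5.5), Lemma 7 applies with $\delta_0\lesssim\varepsilon+h^{1/4}\Gamma'$. Absorbing the small terms gives

$$\|\dot y\|_*+\|q\|_Q+|\dot\sigma|_b\lesssim\varepsilon. \tag{6.7}$$

In particular $\|\dot\sigma\|\lesssim\varepsilon$.

**Step 4: the energy estimate.** Take $p=q$ in (6.6). By (6.7), $B(\dot y,q)=O(\varepsilon^2)$.

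Next take $w=\dot y$ in (6.5). The term $\omega(\dot y,\dot y)$ vanishes. The remainder and $\ell_1(y,\dot\sigma)$ are $O(\varepsilon^2)$. Hence

$$A(y,\dot y)-\ell_2(\sigma,\dot\kappa)+\mathcal D(\dot y)=O(\varepsilon^2). \tag{6.8}$$

Define

$$\mathcal E=\tfrac12A(y,y)-\ell_2(\sigma,\kappa)+\mathcal D(y)+C_2\big(\|\sigma\|^2+|\sigma|_b^2+h^{2r}\big).$$

For $C_2$ large, (5.4), (5.5) and Young's inequality give $\mathcal E\simeq\varepsilon^2$.

The derivative $\dot{\mathcal E}$ is the left side of (6.8) plus

$$\tfrac12\dot A(y,y)-\dot\ell_2(\sigma,\kappa)-\ell_2(\dot\sigma,\kappa)+\dot{\mathcal D}(y)+C_2\frac d{dt}\big(\|\sigma\|^2+|\sigma|_b^2\big).$$

Each term is $O(\varepsilon^2)$ by (5.5) and (6.7). For the last one, note that $|\sigma|_b$ is a time-independent Hilbert norm of $b(\sigma,\cdot)\in V_h'$. The derivative of this functional is $\dot b(\sigma,\cdot)+b(\dot\sigma,\cdot)$, which has norm $O(\varepsilon)$.

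So $\dot{\mathcal E}\lesssim\mathcal E$. Gronwall's inequality gives $\varepsilon(t)\le Ch^r$ while the solution stays in the tube, with $C$ independent of $h$. For small $h$ we have $Ch^r<\frac12h^{15/4}$. The solution therefore never reaches the boundary of the tube, and it exists on $[0,t_*]$. Together with (6.7) and (2.7), this proves the estimate in assertion 2.

**Step 5: the remaining assertions.** We also obtain $\|z_h-z\|_h+\|m_h-m\|_h\lesssim h^r$. For $j\le2$, the elementwise $j$-th derivatives of the errors are thus $O(h^{r-j})$ in $L^2$ and $O(h^{r-j-3/2})$ uniformly.

This gives the positivity of $g_h$ and $N_h$. It also gives assertion 3, because the Riemann tensor is a smooth function of the 2-jet of $g$, and the momentum constraint is a smooth function of the 1-jet of $(g,K)$.

Invertibility of the system in Step 2 implies that $D\Phi$ is onto $Q_h'$ and that $\omega_{z_h}$ is nondegenerate on its kernel. So (2.6) defines symplectic submanifolds. On the manifold of nearby discrete solutions, the differential of the action (2.4) over $[0,t]$ is the boundary term $(K_h,dg_h)_{g_h}\big|_0^t$. Taking the exterior derivative shows that the flow preserves $\omega$. This proves assertion 4. ∎

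**Remark.** The restriction $r\ge4$ is used only to absorb the nonlinear remainders. Sections 3–5 hold for every $r\ge1$. Steps 2–4, without the remainder and interpolation terms, show that the scheme linearized at any solution satisfying the Assumption is uniformly stable for all $r\ge1$:

$$\|y(t)\|_Z\le C\|y(0)\|_Z,\qquad 0\le t\le t_* .$$
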